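\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,hyperref}
\usepackage{palatino}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Bun}{Bun}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\lie}{\mathfrak}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\tl}{\tilde{\lambda}}
\allowdisplaybreaks
\title[Saturation for regular weights]{Saturation for Regular Weights\\ of Simply Laced Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Saturation, Tensor Product Multiplicities, Exceptional Groups, Opers, Hecke Modifications}
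\subjclass[2020]{17B10 (05E10, 14H60)}

\begin{document}

\begin{abstract}
We prove the saturation conjecture of Kapovich-Millson for regular highest weights in every simply laced type, including $E_6$, $E_7$ and $E_8$. The theorem holds for any number of tensor factors, and one weight may be singular when there are four or more. The required invariant is a root of an explicit determinant. We show that this determinant is nonzero using rational curves supplied by the Gaudin model.
\end{abstract}

\maketitle

\section{Introduction}

The saturation theorem of Knutson-Tao \cite{KT} says that a Littlewood-Richardson coefficient is nonzero as soon as some dilate of it is nonzero. Nonvanishing is therefore decided by linear inequalities, namely those of Horn's eigenvalue problem. Within type $A$ the theorem has been extended to refined coefficients by Kushwaha-Raghavan-Viswanath \cite{KRV} and to flagged skew coefficients by Kundu-Raghavan-Sathish Kumar-Viswanath \cite{KRSV}. Both extensions rest on hives.

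In other types, the question is open even for ordinary tensor product multiplicities. Kapovich-Millson \cite{KM1} conjectured that saturation holds for every simply laced group, and for groups of any type when the weights are regular. In type $D$, the first conjecture was proved for $\mathrm{Spin}(8)$ in \cite{KKM}, for $\mathrm{Spin}(10)$ and $\mathrm{Spin}(12)$ in \cite{Ki}, and in the stable range in \cite{Min}. A recent preprint \cite{OAI} treats all even spin groups. For $E_6$, $E_7$ and $E_8$, the general theorem of \cite{KM2} produces an invariant only after dilating the weights by $36$, $144$ and $3600$ respectively. In this paper we prove saturation, with no dilation, for regular weights in all simply laced types. Triples which contain a singular weight are not settled here.

We use neither hives nor paths. A tuple of weighted flags determines a principal bundle on the projective line, and there is an invariant which vanishes exactly when this bundle is nontrivial. Determinants of this kind give the invariants in type $A$ \cite{DW,Bel}. To find one trivial bundle, we use the correspondence between eigenvectors of the Gaudin model and rational curves in the flag variety \cite{MV,Fr,FFT,Ry}. What remains is a statement about weights, and only its proof involves a short check by Dynkin type.

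\section{Preliminaries and Statements of Main Theorems}\label{s:prelims}

Let $\lie g$ be a complex simple Lie algebra of type $A$, $D$ or $E$. (The semisimple case follows by treating each simple factor separately.) Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\omega_1,\dots,\omega_r$ the fundamental weights and $\rho=\sum_a\omega_a$. We write $Q$ for the root lattice, $\theta$ for the highest root, $h$ for the Coxeter number, $W$ for the Weyl group and $w_0$ for its longest element. We normalize the invariant form by $\pair{\alpha}{\alpha}=2$ for all roots $\alpha$, and use it to identify weights with coweights. Then
\begin{equation}\label{eq:killing}
\sum_{\alpha}\pair{x}{\alpha}\,\alpha=2h\,x ,
\end{equation}
where the sum runs over all roots.

For a weight $x$, put $x_a=\pair{x}{\alpha_a}$ and $x^*=-w_0x$, and let $x^+$ be the dominant element of $Wx$. A dominant weight $x$ is \emph{regular} if every $x_a\geq 1$, and \emph{singular} otherwise. We write $x\leq y$ if $y-x$ is a non-negative real combination of simple roots.

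For $\xi$ dominant, $V_\xi$ denotes the irreducible module of highest weight $\xi$. Its set of weights is
\[
\Pi(\xi)=\{x\in\xi+Q: x^+\leq\xi\}=(\xi+Q)\cap\conv(W\xi).
\]
The numbers that we study are
\[
c(\lambda_1,\dots,\lambda_s)=\dim\,(V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_s})^{\lie g}.
\]
We shall use the following known facts.
\begin{enumerate}
\item[(F1)] The tuples with $c(\lambda_1,\dots,\lambda_s)>0$ form a semigroup under addition.
\item[(F2)] For arbitrary weights $\mu_1,\dots,\mu_k$, the module $V_{(\mu_1+\cdots+\mu_k)^+}$ occurs in $\bigotimes_j V_{\mu_j^+}$. This is the PRV theorem of Kumar \cite{Ku} and Mathieu \cite{Ma}, applied $k-1$ times.
\item[(F3)] If $x\in\Pi(\xi)$ and $\gamma$ is a root with $\pair{x}{\gamma}\geq1$, then $x-\gamma\in\Pi(\xi)$.
\item[(F4)] Every nonzero dominant element $x$ of $Q$ satisfies $x\geq\theta$; see \cite{Ste}.
\end{enumerate}

Our first result deduces the existence of an invariant from that of an invariant in a different tensor product.

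\begin{theorem}\label{thm:criterion}
Let $\lambda_1,\dots,\lambda_s$ and $\kappa_1,\dots,\kappa_l$ be dominant weights, and let $\tl_1,\dots,\tl_s$ be regular dominant weights. Suppose that
\begin{equation}\label{eq:budget}
\sum_{i=1}^s(\tl_i-\lambda_i)^+ +\sum_{j=1}^l\kappa_j=(s-2)\rho .
\end{equation}
Then
\[
c(\tl_1-\rho,\dots,\tl_s-\rho,\kappa_1,\dots,\kappa_l)>0\implies c(\lambda_1,\dots,\lambda_s)>0 .
\]
\end{theorem}

For instance, if $\lambda,\mu,\nu$ are regular and $c(\lambda-\rho,\mu-\rho,\nu-\rho,\omega_1,\dots,\omega_r)>0$, then $c(\lambda,\mu,\nu)>0$. The second result allows us to verify such a hypothesis.

\begin{theorem}\label{thm:weights}
Let $\zeta$ be a regular dominant weight. Every weight of $V_\zeta$ is a sum of Weyl conjugates of fundamental weights, in which exactly $\zeta_a$ of the summands are taken from $W\omega_a$ for each $a$.
\end{theorem}

Together they give our main theorem.

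\begin{theorem}\label{thm:main}
Let $s\geq3$, and let $\lambda_1,\dots,\lambda_s$ be dominant weights whose sum lies in $Q$. Suppose that all of them are regular, or that $s\geq4$ and at most one of them is singular. Then
\[
c(N\lambda_1,\dots,N\lambda_s)>0\text{ for some }N\geq1\implies c(\lambda_1,\dots,\lambda_s)>0 .
\]
\end{theorem}

The converse holds by (F1), and the congruence modulo $Q$ is clearly necessary. Recall that some dilate of a tuple has an invariant exactly when the corresponding coadjoint orbits of the compact form contain elements with sum zero. This condition is given by finitely many explicit linear inequalities \cite{BS}. We therefore obtain:

\begin{corollary}
\begin{enumerate}
\item For regular $\lambda,\mu,\nu$, we have $c(\lambda,\mu,\nu)>0$ if and only if $\lambda+\mu+\nu\in Q$ and the three coadjoint orbits contain elements with sum zero.
\item If $m\geq3$ and $\lambda_1,\dots,\lambda_m$ are regular, then the highest weights occurring in $\bigotimes_iV_{\lambda_i}$ are all the points of $\sum_i\lambda_i+Q$ in a convex polytope. It is the set of dominant elements in the sum of the coadjoint orbits.
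\end{enumerate}
\end{corollary}

We prove Theorem~\ref{thm:criterion} in \S\S\ref{sec:det}--\ref{sec:curves}, Theorem~\ref{thm:weights} in \S\ref{sec:weights} and the appendix, and Theorem~\ref{thm:main} in \S\ref{sec:saturation}.

\section{An invariant attached to Hecke modifications}\label{sec:det}

In this section we reduce the existence of an invariant to the triviality of one principal bundle. Let $G$ be the adjoint group of $\lie g$. Let $T\subset B\subset G$ be the maximal torus and the Borel subgroup corresponding to the positive roots, and let $N$, $N^-$ be the two maximal unipotent subgroups. Every weight $\lambda$ defines a cocharacter $t\mapsto t^\lambda$ of $T$.

\subsection{The bundles $E_x$}
Fix dominant weights $\lambda_1,\dots,\lambda_s$ and distinct points $z_1,\dots,z_s\in\CC$. Put $t_i=z-z_i$ and $X=(G/B)^s$. Given $x=(g_1B,\dots,g_sB)\in X$, let $E_x$ be the $G$-bundle on $\PP^1$ which equals the trivial bundle away from the $z_i$, and for which $g_i\,t_i^{-\lambda_i}$ is a local frame at $z_i$.

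Since $\lambda_i$ is dominant, $t^{\lambda_i}b\,t^{-\lambda_i}$ is regular at $t=0$ for all $b\in B$. Hence $E_x$ depends only on $x$, and the $E_x$ form an algebraic family over $X$. The sections of $\ad E_x$ near $z_i$ form the lattice $\Ad(g_i)\Lambda_i$, where
\[
\Lambda_i=\lie t[[t_i]]\oplus\bigoplus_\alpha t_i^{-\pair{\lambda_i}{\alpha}}\,\lie g_\alpha[[t_i]] .
\]

\begin{proposition}\label{prop:theta}
If $E_x$ is trivial for some $x\in X$, then $c(\lambda_1,\dots,\lambda_s)>0$.
\end{proposition}

We first obtain an invariant for the weights $2h\lambda_i$, and then extract its $2h$-th root.

\subsection{The theta divisor}
Let $\Bun$ be the smooth stack of topologically trivial $G$-bundles on $\PP^1$. For $E$ in $\Bun$, the bundle $\ad E(-1)$ has Euler characteristic zero. So the inverse of its determinant of cohomology has a canonical section $\vartheta$, which vanishes exactly where $H^0(\ad E(-1))\neq0$. The following lemma is a case of the computation of Dynkin indices in \cite{KNR}. We include the proof.

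\begin{lemma}\label{lem:index}
The section $\vartheta$ vanishes exactly at the nontrivial bundles, and its divisor is $2h\,\Theta$ for a Cartier divisor $\Theta$ on $\Bun$.
\end{lemma}

\begin{proof}
By Grothendieck's theorem, the points of $\Bun$ are the bundles $\OO(\xi)$ with $\xi\in Q$ dominant, and
\[
\ad\OO(\xi)=\OO^r\oplus\bigoplus_\alpha\OO(\pair{\xi}{\alpha}).
\]
This gives the first assertion. The point $\OO(\xi)$ has codimension
\[
h^1(\ad\OO(\xi))=\sum_{\alpha>0}\max(\pair{\xi}{\alpha}-1,\,0).
\]
If this equals $1$, then $\pair{\xi}{\theta}=2$ and $\pair{\xi}{\alpha}\in\{0,1\}$ for the other positive roots. Thus $\xi-\theta$ is an element of $Q$ whose pairings with all roots lie in $\{-1,0,1\}$. By (F4) it is zero. So the divisor of $\vartheta$ is a multiple of the closure $\Theta$ of the point $\OO(\theta)$.

To find the multiplicity, take the family of extensions of $\OO(1)$ by $\OO(-1)$ with class $\epsilon\in H^1(\OO(-2))=\CC$. Extend its structure group through the homomorphism $SL_2\to G$ attached to $\theta$. The Kodaira-Spencer class at $\epsilon=0$ spans $H^1(\ad\OO(\theta))$, so the multiplicity may be computed on this family.

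The family is equivariant for the torus of $SL_2$, which acts on $\epsilon$ with weight $\pm2$. By \eqref{eq:killing}, it acts on the determinant line at $\epsilon=0$ with weight
\[
\pm\sum_\alpha\pair{\theta}{\alpha}\,\chi\bigl(\OO(\pair{\theta}{\alpha}-1)\bigr)=\pm\sum_\alpha\pair{\theta}{\alpha}^2=\pm4h .
\]
The section $\vartheta$ is invariant and is nonzero for $\epsilon\neq0$. Hence it vanishes to order $2h$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
Choose $M\geq1$ with $M\geq\pair{\lambda_i}{\theta}$ for all $i$. Let $U$ be the space of $\lie g$-valued rational functions which vanish at $\infty$, have poles of order at most $M$ at the $z_i$, and have no other poles. Let $\mathcal Q_i$ be the homogeneous vector bundle on the $i$-th factor of $X$ associated to the $B$-module $t_i^{-M}\lie g[[t_i]]/\Lambda_i$. Taking Laurent expansions gives a $G$-equivariant map
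\[
U\otimes\OO_X\longrightarrow\bigoplus_i\mathcal Q_i
\]
between bundles of rank $sM\dim\lie g$. This two-term complex computes the cohomology of $\ad E_x(-1)$. Let $\Delta$ be its determinant.

The root $\alpha$ occurs in the fibre of $\mathcal Q_i$ with multiplicity $M-\pair{\lambda_i}{\alpha}$. By \eqref{eq:killing}, the weights of this fibre add up to $-2h\lambda_i$. So $\Delta$ is an invariant section of $\mathcal L^{2h}$, where $\mathcal L$ is the line bundle on $X$ with
\[
H^0(X,\mathcal L)=V_{\lambda_1}^*\otimes\cdots\otimes V_{\lambda_s}^* .
\]

Suppose that one $E_x$ is trivial. Then $\Delta\neq0$. As $X$ is connected, the family defines a morphism $X\to\Bun$, and $\Delta$ is the pullback of $\vartheta$. By Lemma~\ref{lem:index}, the divisor of $\Delta$ is $2hD$ for an effective $G$-stable divisor $D$.

The Picard group of $X$ is torsion free, so $\OO(D)\cong\mathcal L$. A section of $\mathcal L$ with divisor $D$ spans a $\lie g$-stable line. It is invariant because $\lie g$ is simple.
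\end{proof}

\section{Horizontal curves in the flag variety}\label{sec:curves}

We now construct a point $x$ with $E_x$ trivial, and so prove Theorem~\ref{thm:criterion}. Fix nonzero elements $f_a\in\lie g_{-\alpha_a}$.

\subsection{Curves with prescribed ramification}

\begin{definition}
A morphism $\sigma:\PP^1\to G/B$ is \emph{horizontal} if its local lifts $g(t)\in G$ satisfy
\[
g^{-1}g'\in\lie b+\sum_a\phi_a(t)f_a,
\]
with no $\phi_a$ identically zero. The \emph{ramification} of $\sigma$ at a point is the dominant weight $\eta$ such that $\eta_a$ is the order of vanishing of $\phi_a$ at that point.
\end{definition}

We need the following consequence of the description of the spectrum of the Gaudin model.

\begin{theorem}[\cite{Fr,FFT,Ry}]\label{thm:gaudin}
Let $y_1,\dots,y_k\in\CC$ be distinct, and let $\eta^{(1)},\dots,\eta^{(k)}$ be dominant weights with $c(\eta^{(1)},\dots,\eta^{(k)})>0$. Then there is a horizontal curve which has ramification $\eta^{(j)}$ at $y_j$ and is unramified at all other points of $\PP^1$.
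\end{theorem}

\begin{remark}
In the references this is stated in terms of opers for the Langlands dual Lie algebra, which here is $\lie g$ itself. The Gaudin algebra is commutative and acts on the space of invariants, so it has an eigenvector there. The eigenvalue is an oper with trivial monodromy. It has a regular singularity at $y_j$, with residue the Weyl orbit of $-(\eta^{(j)}+\rho)$, and is regular at all other points. We use only this direction of the bijection in \cite{Ry}.

In a flat trivialization, the $B$-reduction of the oper is a rational map to $G/B$, which extends to a horizontal curve. A point of ramification $\eta$ has residue the orbit of $-(\eta+\rho)$, so the residue determines the ramification. A change of sign conventions replaces all the weights by their duals, which does not affect $c$.
\end{remark}

\subsection{A local computation}

\begin{lemma}\label{lem:local}
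Let $\tl$ be regular dominant, let $\lambda$ be any weight, and put $\kappa=(\tl-\lambda)^+$. Suppose that a horizontal curve $\sigma$ has $\sigma(0)=B$ and has ramification $\tl-\rho$ at $t=0$. Write $\sigma(t)=n(t)B$ with $n\in N^-[[t]]$ and $n(0)=1$. Then
\[
t^{\lambda}\,n(t)\in G[[t]]\;t^{\tl-\kappa}\,N((t)) .
\]
\end{lemma}

\begin{proof}
By hypothesis,
\[
n^{-1}n'=\sum_at^{\tl_a-1}u_a(t)f_a\qquad\text{with }u_a(0)\neq0 .
\]
Solve this equation by iterated integration in the adjoint representation. We find that the component of $n$ of weight $-\beta$ is divisible by $t^{\pair{\tl}{\beta}}$. Hence $m=t^{\tl}\,n\,t^{-\tl}$ lies in $N^-[[t]]$.

Differentiating gives
\[
t\,m^{-1}m'=\Ad(m^{-1})\tl+\sum_au_af_a-\tl .
\]
Setting $t=0$, we see that $R=\Ad(m(0)^{-1})\tl$ equals $\tl-\sum_au_a(0)f_a$.

We claim that the flag $m(0)B$ is opposite to every Borel subgroup $B'$ containing $T$. Write $\Ad(m(0)^{-1})\lie b'=\Ad(b\dot v)\lie b$ with $b\in B$ and $v\in W$. This subalgebra contains $R$, so $\Ad(b^{-1})R\in\Ad(\dot v)\lie b$. But $\Ad(b^{-1})R$ has a nonzero component in every $\lie g_{-\alpha_a}$. This forces $v=w_0$ and proves the claim.

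Put $\gamma=\lambda-\tl$, and choose $B'$ so that $\gamma$ is dominant for $B'$. Let $N'$ be its unipotent radical, and let $\dot wB\dot w^{-1}$ be the opposite Borel subgroup containing $T$. Then $w^{-1}\gamma$ is antidominant, so it equals $-\kappa$. By the claim, $m=u\,\dot w\,b$ with $u\in N'[[t]]$ and $b\in B[[t]]$. Therefore
\[
t^\lambda n=t^\gamma m\,t^{\tl}=(t^\gamma u\,t^{-\gamma})\,\dot w\cdot t^{-\kappa}\,b\,t^{\tl}.
\]
Here $t^\gamma u\,t^{-\gamma}\in N'[[t]]$ and $t^{-\kappa}b\,t^{\tl}\in T[[t]]\,t^{\tl-\kappa}N((t))$. The lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
Choose distinct points $z_1,\dots,z_s,y_1,\dots,y_l\in\CC$. By Theorem~\ref{thm:gaudin}, there is a horizontal curve $\sigma$ with ramification $\tl_i-\rho$ at $z_i$, ramification $\kappa_j$ at $y_j$, and no other ramification. We show that $E_x$ is trivial for
\[
x=(\sigma(z_1),\dots,\sigma(z_s)).
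\]

The curve $\sigma$ is a reduction to $B$ of the trivial $G$-bundle. For a root $\alpha$, let $L_\alpha$ be the line bundle associated to this reduction and the character $\alpha$. The functions $\phi_a$ define a nonzero map from the tangent bundle $\OO(2)$ of $\PP^1$ to $L_{-\alpha_a}$. Counting its zeros gives
\begin{equation}\label{eq:plucker}
\deg L_{\alpha_a}=-2-\sum_i\pair{\tl_i-\rho}{\alpha_a}-\sum_j\pair{\kappa_j}{\alpha_a}.
\end{equation}

Away from the $z_i$, the curve $\sigma$ is also a reduction of $E_x$. Since $G/B$ is complete, this reduction extends over the $z_i$. Let $L'_\alpha$ be the associated line bundles.

Near $z_i$, write $\sigma=g_i\,n(t_i)B$ as in Lemma~\ref{lem:local}, and put $\pi_i=\tl_i-(\tl_i-\lambda_i)^+$. The lemma provides $k\in G[[t_i]]$ and $n_1\in N((t_i))$ with
\[
g_i\,t_i^{-\lambda_i}\,k=g_i\,n\cdot n_1\,t_i^{-\pi_i}.
\]
The left side is a frame of $E_x$ at $z_i$. The right side shows that it lies in the reduction, and that $L'_\alpha$ is generated at $z_i$ by $t_i^{-\pair{\pi_i}{\alpha}}$ times a generator of $L_\alpha$. Hence, by \eqref{eq:plucker} and \eqref{eq:budget},
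\begin{align*}
\deg L'_{\alpha_a}&=\deg L_{\alpha_a}+\sum_i\pair{\pi_i}{\alpha_a}\\
&=s-2-\Bigl\langle\sum_i(\tl_i-\lambda_i)^++\sum_j\kappa_j,\ \alpha_a\Bigr\rangle=0 .
\end{align*}

So $E_x$ has a reduction to $B$ whose associated $T$-bundle is trivial. As $H^1(\PP^1,\OO)=0$, this $B$-bundle is trivial, and hence so is $E_x$. Now apply Proposition~\ref{prop:theta}. \qed

\section{Weights as sums of extremal weights}\label{sec:weights}

We prove Theorem~\ref{thm:weights} by removing one fundamental weight at a time. This section gives a condition under which the removal is possible. The appendix checks that the condition can be met.

Let $I$ be a set of nodes of the Dynkin diagram. We write $W_I$ for its Weyl group, and $x^I$ for the orthogonal projection of $x$ to the span of the $\alpha_b$ with $b\in I$. If $I$ is connected, $\theta_I$ denotes its highest root. A node $a$ of a connected $I$ is \emph{minuscule in $I$} if $\pair{\omega_a}{\theta_I}=1$, and \emph{adjoint in $I$} if $\omega_a^I=\theta_I$.

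Note that if $a$ is minuscule or adjoint in $I$, then it is minuscule in every smaller connected subdiagram containing it.

\begin{definition}\label{def:adm}
Let $\xi$ be a dominant weight and $a$ a node. The pair $(\xi,a)$ is \emph{admissible} if, for every connected $I$ containing $a$, one of the following holds:
\begin{enumerate}
\item[(i)] $a$ is minuscule in $I$;
\item[(ii)] $a$ is adjoint in $I$ and $\xi^I\neq0$;
\item[(iii)] $-\omega_a^I\in\conv(W_I\,\xi^I)$.
\end{enumerate}
\end{definition}

Condition (iii) says that $\omega^I_{a^*}\leq\xi^I$, where $a\mapsto a^*$ is the opposition involution of $I$. In particular, $(\xi,a)$ is admissible whenever $\xi$ is regular, since $\xi^I-\omega^I_{a^*}$ is then dominant for $I$.

\begin{lemma}\label{lem:least}
Let $\xi$ be dominant, and let $y\in\xi+Q$ satisfy $y\leq\xi$. If $\pair{y}{\delta}\geq-1$ for all positive roots $\delta$, then $y\in\Pi(\xi)$.
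\end{lemma}

\begin{proof}
This is clear if $y$ is dominant. Otherwise $y_b=-1$ for some $b$. Then $\pair{\xi-y}{\alpha_b}>0$, so $\alpha_b$ occurs in $\xi-y$. Thus $s_by=y+\alpha_b$ satisfies the same hypotheses, and we conclude by induction on the height of $\xi-y$.
\end{proof}

The first case of the next proof uses the covers in dominance order found by Stembridge \cite{Ste}. The third adapts a convexity argument of Chiriv\`i-Kumar-Maffei \cite{CKM}.

\begin{proposition}\label{prop:peel}
If $(\xi,a)$ is admissible, then $\kappa-\omega_a\in\Pi(\xi)$ for every dominant $\kappa\in\Pi(\xi+\omega_a)$. Consequently,
\[
\Pi(\xi+\omega_a)\subset\Pi(\xi)+W\omega_a .
\]
\end{proposition}

\begin{proof}
Put $\zeta=\xi+\omega_a$ and $\beta=\zeta-\kappa$. We use induction on the height of $\beta$, the case $\beta=0$ being trivial. For a set $K$ of nodes, let $\beta_K$ be the part of $\beta$ supported on $K$. Then
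\begin{equation}\label{eq:restrict}
\pair{\beta_K}{\alpha_b}\geq\pair{\beta}{\alpha_b}=\zeta_b-\kappa_b\qquad(b\in K).
\end{equation}
Let $Z$ be the connected component containing $a$ of $\{b:\kappa_b=0\}$, with $Z=\emptyset$ if $\kappa_a>0$.

\smallskip\noindent\emph{Case 1: $Z$ is empty, or $a$ is minuscule in $Z$.}
If $\kappa$ vanishes at no node of $\supp\beta$, let $\gamma$ be a simple root occurring in $\beta$. Otherwise let $K$ be a connected component of $\{b\in\supp\beta:\kappa_b=0\}$, and put $\gamma=\theta_K$. In the second situation, $\beta_K\geq\theta_K$ by \eqref{eq:restrict} and (F4). So $\gamma\leq\beta$ in both.

Let $c$ be a node outside $\supp\gamma$ and adjacent to it. If $c\in\supp\beta$, then $\kappa_c\geq1$ by construction. If $c\notin\supp\beta$, then $\kappa_c\geq-\pair{\beta}{\alpha_c}\geq1$. Since $\pair{\gamma}{\alpha_c}\geq-1$, the weight $\kappa+\gamma$ is dominant.

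By induction, $x=\kappa+\gamma-\omega_a$ lies in $\Pi(\xi)$. Also $\pair{\omega_a}{\gamma}\leq1$, because $a\in K$ implies $K\subset Z$. Hence $\pair{x}{\gamma}\geq1$, and (F3) gives $\kappa-\omega_a\in\Pi(\xi)$.

\smallskip\noindent\emph{Case 2: $a$ is adjoint in $Z$.}
Admissibility gives $\xi^Z\neq0$. By \eqref{eq:restrict}, we have $\pair{\beta_Z-\theta_Z}{\alpha_b}\geq\xi_b$ for $b\in Z$. So $\beta_Z-\theta_Z$ is nonzero and dominant for $Z$, and (F4) gives $\beta\geq2\theta_Z$.

The reflection in $\theta_Z$ sends $\kappa-\omega_a$ to $y=\kappa-\omega_a+2\theta_Z$, and $y\leq\xi$. The weight $y-\theta_Z$ vanishes on $Z$. It is dominant, since $\kappa_c\geq1$ at the nodes $c$ adjacent to $Z$. Therefore $\pair{y}{\delta}\geq\pair{\theta_Z}{\delta}\geq-1$ for all positive roots $\delta$, and Lemma~\ref{lem:least} applies.

\smallskip\noindent\emph{Case 3: $Z$ is nonempty, and $a$ is neither minuscule nor adjoint in $Z$.}
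Now (iii) holds for every connected $I\supset Z$. The weight $\kappa$ lies in the polytope
\[
\mathcal P=\{y\text{ real and dominant}: y\leq\zeta,\ y_b=0\text{ for }b\in Z\}.
\]
Let $y$ be a vertex of $\mathcal P$, and put $I=\{b:y_b=0\}$ and $S=\supp(\zeta-y)$.

A node $b\in I\setminus S$ has no neighbour in $S$, for otherwise $y_b>\zeta_b\geq 0$. Suppose that $S\not\subset I$. Then some nonzero $v$ in the span of $\{\alpha_b:b\in S\}$ is orthogonal to $\alpha_b$ for all $b\in S\cap I$, and hence for all $b\in I$. This gives $y\pm\epsilon v\in\mathcal P$ for small $\epsilon$, a contradiction.

So $S\subset I$, and therefore $y=\zeta-\zeta^I$. It follows that
\[
y-\omega_a=(\xi-\xi^I)-\omega_a^I .
\]
Let $I_0$ be the component of $I$ containing $Z$. Then $\omega_a^I=\omega_a^{I_0}$, and $-\omega_a^{I_0}\in\conv(W_{I_0}\xi^{I_0})$ by (iii). For every other component $I_1$, we have $0\in\conv(W_{I_1}\xi^{I_1})$. Hence $y-\omega_a\in\conv(W_I\xi)$.

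As this holds for each vertex, $\kappa-\omega_a$ lies in $\conv(W\xi)$. It also lies in $\xi+Q$, so it belongs to $\Pi(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
If $\zeta_a\geq2$ for some $a$, then $\zeta-\omega_a$ is regular, so $(\zeta-\omega_a,a)$ is admissible. By Proposition~\ref{prop:peel} and induction, we are reduced to the case $\zeta=\rho$. This is Proposition~\ref{prop:rho} in the appendix.
\end{proof}

\section{Proof of the saturation theorem}\label{sec:saturation}

The next lemma passes from an invariant at some dilation to one at no dilation, at the cost of a bounded error. It is an elementary substitute for the formula relating the volume function of Horn's problem to tensor product multiplicities \cite{CMZ}.

\begin{lemma}\label{lem:frobenius}
Let $m\geq2$. Let $\lambda_1,\dots,\lambda_m$ be regular dominant, and let $\nu\in\sum_i\lambda_i+Q$ be dominant. Suppose that $V_{N\nu}$ occurs in $\bigotimes_iV_{N\lambda_i}$ for some $N\geq1$. Then there is a component $V_{\nu'}$ of $\bigotimes_iV_{\lambda_i-\rho}$ such that
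\[
\nu-\nu'-\rho\in\Pi((m-1)\rho).
\]
\end{lemma}

\begin{proof}
Let $\chi_\xi$ be the character of $V_\xi$, and let $\psi_k$ be the ring endomorphism $e^x\mapsto e^{kx}$. For $\xi$ dominant, the Weyl character formula gives
\[
\psi_k(\chi_\xi)\,\chi_{(k-1)\rho}=\chi_{k(\xi+\rho)-\rho}.
\]
Write $\prod_i\chi_{\lambda_i-\rho}=\sum_{\nu'}c_{\nu'}\chi_{\nu'}$. Apply $\psi_k$ and multiply by $\chi_{(k-1)\rho}^m$ to get
\begin{equation}\label{eq:adams}
\prod_i\chi_{k\lambda_i-\rho}=\sum_{\nu'}c_{\nu'}\,\chi_{k(\nu'+\rho)-\rho}\;\chi_{(k-1)\rho}^{\,m-1}.
\end{equation}

Take $k\equiv1\pmod N$. We have $k\lambda_i-\rho=(k-1)\lambda_i+(\lambda_i-\rho)$. So by (F1), the left side of \eqref{eq:adams} contains the irreducible character of highest weight
\[
\xi_k=(k-1)\nu+\sum_i(\lambda_i-\rho).
\]
Hence, for some $\nu'$ with $c_{\nu'}>0$, the difference $\xi_k-k(\nu'+\rho)+\rho$ is a weight of $V_{(k-1)\rho}^{\otimes(m-1)}$. In particular it lies in $(k-1)(m-1)\conv(W\rho)$.

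One $\nu'$ serves for infinitely many $k$. Dividing by $k$ and passing to the limit, we obtain $\nu-\nu'-\rho\in(m-1)\conv(W\rho)$. Finally $\nu'\equiv\sum_i\lambda_i-m\rho$ modulo $Q$, so $\nu-\nu'-\rho\equiv(m-1)\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $m=s-1$. We may assume that $\lambda_1,\dots,\lambda_m$ are regular. Apply Lemma~\ref{lem:frobenius} to $\nu=\lambda_s^*$, and put
\[
\gamma=\nu-\nu'-\rho\in\Pi((s-2)\rho).
\]
Write $\gamma=w\gamma^+$ with $w\in W$. Let $J=\emptyset$ if $\nu$ is regular, and let $J=\{a:\gamma^+_a>0\}$ otherwise. Define
\[
\rho_J=\sum_{a\in J}\omega_a,\qquad \kappa=\gamma^+-\rho_J,\qquad \zeta=(s-2)\rho-\rho_J,\qquad \tilde\nu=\nu-w\rho_J .
\]
(For singular $\nu$, this splitting of $\gamma$ is modelled on Steinberg's basis \cite{St}.)

The weight $\zeta$ is regular, because $J\neq\emptyset$ only if $s\geq4$. The weight $\kappa$ is dominant and lies in $\Pi(\zeta)$. We also have
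\[
\tilde\nu=\nu'+\rho+w\kappa .
\]

We claim that $\tilde\nu$ is regular dominant. This is clear if $\nu$ is regular. Otherwise fix a node $b$, and consider the root $\delta=w^{-1}\alpha_b$, for which $\pair{\gamma^+}{\delta}=\gamma_b$.
\begin{itemize}
\item If $\gamma_b>0$, then $\delta$ is positive, so $\pair{\kappa}{\delta}\geq0$ and $\tilde\nu_b\geq1$.
\item If $\gamma_b=0$, then the support of $\delta$ avoids $J$, so $\pair{\kappa}{\delta}=0$ and $\tilde\nu_b\geq1$.
\item If $\gamma_b<0$, then $\delta$ is negative and its support meets $J$. So $\pair{\rho_J}{\delta}\leq-1$ and $\tilde\nu_b\geq\nu_b+1$.
\end{itemize}
This proves the claim.

By Theorem~\ref{thm:weights}, we can write $w\kappa=v_1+\cdots+v_l$, where $v_j\in W\kappa_j$ for fundamental weights $\kappa_j$ with $\sum_j\kappa_j=\zeta$. The weight $\tilde\nu-\rho=\nu'+\sum_jv_j$ is dominant. So by (F2), $V_{\tilde\nu-\rho}$ occurs in $V_{\nu'}\otimes\bigotimes_jV_{\kappa_j}$.

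Put $\tl_i=\lambda_i$ for $i<s$, and $\tl_s=\tilde\nu^*$. Since $V_{\nu'}$ occurs in $\bigotimes_{i<s}V_{\lambda_i-\rho}$, we obtain
\[
c(\tl_1-\rho,\dots,\tl_s-\rho,\kappa_1,\dots,\kappa_l)>0 .
\]
Moreover $\tl_s-\lambda_s=w_0w\rho_J$, so $(\tl_s-\lambda_s)^+=\rho_J$ and \eqref{eq:budget} holds. Theorem~\ref{thm:criterion} now gives $c(\lambda_1,\dots,\lambda_s)>0$.
\end{proof}

\begin{remark}
The proof shows more than is stated. Under the hypotheses of Theorem~\ref{thm:main}, if some dilate has an invariant, then $E_x$ is trivial for general $x$ and for any choice of the points $z_i$. In other words, the particular invariant $\Delta^{1/2h}$ is nonzero.
\end{remark}

\begin{remark}
For three factors, the argument does not extend as it stands to a singular $\nu$. The weight $\zeta=\rho-\rho_J$ need not be regular then, and Theorem~\ref{thm:weights} fails for singular weights. For example, in type $D_4$ the zero weight of $V_\theta$ is not conjugate to the fundamental weight $\theta$.
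\end{remark}

\section{Appendix: The weights of $V_\rho$}

Here we complete the proof of Theorem~\ref{thm:weights}. We use the numbering of the nodes in \cite{Bou}. Thus $E_n$ has the chain $1,3,4,\dots,n$, with the node $2$ attached to $4$.

\begin{proposition}\label{prop:rho}
$\Pi(\rho)\subset W\omega_1+\cdots+W\omega_r$.
\end{proposition}

\begin{proof}
We remove the nodes one at a time using Proposition~\ref{prop:peel}. When the node $a$ is removed, $\xi$ is the sum of the $\omega_b$ over the nodes $b$ that remain. Every node of a diagram of type $A$ is minuscule. So admissibility has to be checked only on subdiagrams $I$ of type $D$ or $E$, and type $A$ requires no check.

In a diagram of type $D_k$, the three end nodes are minuscule. Any other fundamental weight has the form $(1,\dots,1,0,\dots,0)$ and is self-dual. It is at most the sum $(1,\dots,1,0)$ of the two half-spin weights.

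\smallskip\noindent\emph{Type $D_n$.} Remove $1,2,\dots,n-2$, and then the two spin nodes. Every subdiagram of type $D$ contains both spin nodes, so each step is admissible by the preceding paragraph.

\smallskip\noindent\emph{Type $E_n$.} The subdiagrams to be considered are
\begin{itemize}
\item $D^{(k)}=\{2,\dots,k\}$ for $5\leq k\leq n$, of type $D_{k-1}$ with spin nodes $2,3$;
\item $D'=\{1,\dots,5\}$, of type $D_5$ with spin nodes $2,5$;
\item $E_6,\dots,E_n$.
\end{itemize}
First remove $4,5,3,2,6$, in this order. The table lists, for each of these nodes $a$, all the $I$ in which $a$ is not minuscule, and the condition of Definition~\ref{def:adm} that applies. Its last line is used only for $E_8$, where $7$ is removed next. An inequality refers to the fundamental weights of $I$. Its left side is $\omega_{a^*}$, and its right side involves only nodes that remain.
\[
\renewcommand{\arraystretch}{1.25}
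\begin{array}{c|l}
a&\text{subdiagrams and conditions}\\\hline
4&\text{all }I:\ \omega_4\leq2\omega_4-\alpha_4=\omega_2+\omega_3+\omega_5\\
5&D^{(k)}\ (k\geq6),\,E_7,\,E_8:\ \omega_5\leq\omega_2+\omega_3;\qquad E_6:\ \omega_3\leq\omega_3\\
3&D':\ \text{(ii)};\qquad E_6:\ \omega_5\leq\omega_2+\omega_6;\qquad E_7,\,E_8:\ \omega_3\leq\omega_1+\omega_2\\
2&E_6:\ \text{(ii)};\qquad E_7:\ \omega_2\leq\omega_1+\omega_7;\qquad E_8:\ \omega_2\leq\omega_6\\
6&D^{(7)}:\ \text{(ii)};\qquad E_7:\ \omega_6\leq\omega_1+\omega_7;\qquad D^{(8)},\,E_8:\ \omega_6\leq\omega_7+\omega_8\\\hline
7&D^{(8)}:\ \text{(ii)};\qquad E_8:\ \omega_7\leq\omega_1+\omega_8
\end{array}
\]
The inequality in the row $a=4$ holds because $\omega_4\geq\alpha_4$. The inequality $\omega_6\leq\omega_7+\omega_8$ holds because the difference is $\alpha_7+\alpha_8$. The remaining inequalities in type $E$ can be read off from the coefficients of $\alpha_1,\alpha_2,\dots$ in the fundamental weights \cite{Bou}:
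\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
&E_6&E_7&E_8\\\hline
\omega_1&&(2,2,3,4,3,2,1)&(4,5,7,10,8,6,4,2)\\
\omega_2&(1,2,2,3,2,1)&\frac12(4,7,8,12,9,6,3)&(5,8,10,15,12,9,6,3)\\
\omega_3&&(3,4,6,8,6,4,2)&(7,10,14,20,16,12,8,4)\\
\omega_5&\frac13(4,6,8,12,10,5)&\frac12(6,9,12,18,15,10,5)&(8,12,16,24,20,15,10,5)\\
\omega_6&\frac13(2,3,4,6,5,4)&(2,3,4,6,5,4,2)&(6,9,12,18,15,12,8,4)\\
\omega_7&&\frac12(2,3,4,6,5,4,3)&(4,6,8,12,10,8,6,3)\\
\omega_8&&&(2,3,4,6,5,4,3,2)
\end{array}
\]

In $E_6$, only the minuscule node $1$ is now left. In $E_7$, the nodes $1$ and $7$ are left. We remove $1$, which is adjoint in $E_7$ and minuscule in all smaller subdiagrams, and then the minuscule node $7$. This finishes these two types.

In $E_8$, the nodes $1,7,8$ are left. Put $\Sigma=W\omega_1+W\omega_8$. We must show that every dominant $\kappa\in\Pi(\omega_1+\omega_7+\omega_8)$ lies in $W\omega_7+\Sigma$.

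Call $\pair{x}{x}$ the norm of $x$. The dominant weights of norm at most $10$ are
\[
0,\quad\omega_8,\quad\omega_1,\quad\omega_7,\quad\omega_2,\quad2\omega_8,\quad\omega_1+\omega_8,
\]
of norms $0,2,4,6,8,8,10$. In particular, $W\omega_8$ is the set of roots, and $W\omega_1$ is the set of weights of norm $4$. The five differences
\[
\omega_8-\alpha_1,\quad\omega_1-\alpha_1,\quad\omega_7-(\theta-\alpha_7-\alpha_8),\quad\omega_2-\theta,\quad(\omega_1+\omega_8)-\theta
\]
all have norm $4$, and $\theta-\alpha_7-\alpha_8$ is a root. Hence $\Sigma$ contains every weight of norm at most $10$ which is not in $2Q$.

By the last line of the first table and Proposition~\ref{prop:peel}, we have $\kappa-\omega_7\in\Pi(\omega_1+\omega_8)$. So $\kappa-\omega_7$ has norm at most $10$, and we are done unless $\kappa=\omega_7+2\mu$ with $\mu\in Q$.

In that case $\mu$ is dominant, because $\kappa$ is, and it has norm at most $2$. Thus $\mu=0$ or $\mu=\omega_8$. Then $\kappa-s_7\omega_7=\alpha_7+2\mu$ has norm $2$ or $10$, so it lies in $\Sigma$.
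\end{proof}

\end{document}
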